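# The Polynomial Method Lifts to Graph Streams: Multi-Pass Random Order Lower Bounds for Noise-Tolerant Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a general lifting theorem for graph streams. Take any problem on $n$-vertex bounded-degree graphs, and any streaming algorithm that solves it even after a small constant fraction of the edges is corrupted. If the algorithm makes $p$ passes over a **random order stream** with $S$ bits or qubits of memory, then the problem has **approximate degree** at most $pS\cdot n^{o(1)}$. The problem is not composed with a gadget, and it need not behave well under disjoint unions. The theorem follows from a result on robust communication complexity with many players.

Every lower bound proved by the polynomial method in the bounded-degree model is therefore a streaming lower bound for the tolerant version of the same problem. For example, in random order and with quantum memory, beating a factor of 2 for Max-Cut requires $pS\ge n^{1/3-o(1)}$, and tolerant testing of isomorphism to a fixed graph requires $pS\ge n^{1-o(1)}$.

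## 1 Introduction

A graph streaming algorithm reads the edges of a graph one at a time and keeps little memory. When the order is uniformly random, such algorithms can explore small neighborhoods. This lets them simulate constant-query testers for bounded-degree graphs [MMPS17] and estimate parameters such as the number of connected components [PS18]. Assadi and Sundaresan [AS23], following [CKKP22], showed that in one pass this exploration has an exponential cost. They proved a lower bound for one carefully designed problem, noisy gap cycle counting, and transferred it to others by reductions.

Streaming lower bounds are generally proved in this way, with a separate analysis for each family of hard instances. This is true of Max-Cut in one random order pass [KKS15] and of multi-pass cycle counting [AKSY20, AN21]. It is also true of the multi-pass bounds of Fei, Minzer and Wang for constraint satisfaction [FMW25a, FMW25b, FMW26], which are for adversarial order and classical memory.

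The resulting bounds tend to resemble known query lower bounds, and [FMW26] describes its results as a form of query-to-communication lifting. This suggests a general question.

> *Is there a measure of query hardness that implies streaming hardness for every graph problem, even in random order?*

Some hypothesis is needed. The parity of the number of edges is hard for queries, but one bit of memory computes it. We show that tolerance to noise is enough, and that approximate degree is such a measure.

### 1.1 Approximate Degree and Robust Communication

Let $\mathcal G$ be the set of graphs on $[n]$ with maximum degree at most a constant $d$. A function on $\mathcal G$ has *degree at most $k$* if it is a linear combination of the indicators $\mathbf 1[F\subseteq G]$, where $F$ has at most $k$ edges.

Let $\mathcal Y,\mathcal N\subseteq\mathcal G$ be disjoint. The *approximate degree* $\widetilde{\deg}(\mathcal Y,\mathcal N)$ is the least degree of a function $Q:\mathcal G\to[0,1]$ with $Q\ge 2/3$ on $\mathcal Y$ and $Q\le1/3$ on $\mathcal N$.

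An edge indicator is linear in the indicator variables of the adjacency lists. So the polynomial method [BBC+01], when it proves a query lower bound in the bounded-degree model, bounds this quantity from below.

**Problem 1 ($\delta$-tolerant version of $(\mathcal Y,\mathcal N)$).** A graph $H$ is a *$\delta$-noisy copy* of $G\in\mathcal G$ if at most $\delta n$ edge insertions and deletions make it isomorphic to $G$, ignoring isolated vertices. The input is a simple graph $H$ on a vertex set $[U]$. Accept if $H$ is a $\delta$-noisy copy of a graph in $\mathcal Y$. Reject if it is a $\delta$-noisy copy of a graph in $\mathcal N$.

We take $U\ge Cn$ for a large constant $C$. As in [AS23], we work with robust communication complexity [CCM08], where each edge goes to a uniformly random player. Our players may speak any number of times on a shared blackboard.

> **Result 1.** For all constants $d,\delta,\gamma>0$ and all $\mathcal Y,\mathcal N\subseteq \mathcal G$, any protocol with $\lceil n^\gamma\rceil$ players that solves the $\delta$-tolerant problem with $c\ge1$ bits of communication satisfies $c\ge\Omega\big(n^{-3\gamma}\cdot\widetilde{\deg}(\mathcal Y,\mathcal N)\big)$.

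Approximate degree was known to lift to communication for functions composed with a gadget, most notably by the pattern matrix method [She11]. Here the input is only a noisy copy of the original graph. Random vertex names take the place of the gadget.

### 1.2 Random Order Streaming Lower Bounds

> **Result 2.** Fix $\gamma>0$. A classical or quantum algorithm with $p$ passes and space $S$ that solves the $\delta$-tolerant problem in random order has $pS\ge\Omega\big(n^{-\gamma}\cdot\widetilde{\deg}(\mathcal Y,\mathcal N)\big)$.
>
> In particular, for every $\epsilon>0$, on $n$-vertex graphs with $O(n)$ edges:
>
> 1. a $(2-\epsilon)$-approximation of Max-Cut requires $pS=\Omega(n^{1/3-\gamma})$;
> 2. any constant-factor approximation of the minimum balanced separator requires $pS=\Omega(n^{1/3-\gamma})$;
> 3. a $(7/6-\epsilon)$-approximation of vertex cover size requires $pS=\Omega(n^{1-\gamma})$;
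> 4. tolerant testing of isomorphism to a suitable fixed graph requires $pS=\Omega(n^{1-\gamma})$.

The general statement is the contribution, and the four items show how to use it. Tolerance comes for free when one approximates a parameter that changes little under edge edits. Items 2 and 4 concern global problems that are not sums over components.

For Max-Cut, stronger bounds are known in weaker settings:

- $\widetilde\Omega(\sqrt n)$ for one classical pass in random order [KKS15];
- $pS=\Omega(\sqrt n)$ for classical algorithms in adversarial order [FMW26];
- $\Omega(n)$ for one quantum pass in adversarial order [KP22].

The interaction of random order and quantum memory is also studied in [Vor26]. We know of no earlier polynomial bound that allows polynomially many passes together with quantum memory.

The theorem has two limits. It lifts approximate degree, which can be much smaller than classical query complexity. It also treats passes and space symmetrically, so it does not recover the exponential one-pass bounds of [AS23].

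### 1.3 Our Techniques

With $T=n^\gamma$ players, each player sees a disjoint union of pieces of constant size. Once the vertices have random names, the player holds a multiset of randomly named pieces. We add a few small components to the graph so that the expected number of pieces of each shape does not depend on $G$. Every player's input can then be compared with one fixed Poisson distribution.

The acceptance probability is a sum of products of one function per player. Noise acts on each function as the Poisson noise operator, which makes it exponentially close to a low-degree polynomial in $L^2$. This is the starting point of "bounded independence plus noise" arguments [HLV18, FK18]. It is not enough here, because the players' inputs share vertices and the way they share them depends arbitrarily on $G$.

However, each vertex is seen by at most $d$ players. Finner's inequality [Fin92] therefore controls the product by $L^q$ norms, with $q$ independent of $T$. Plain truncation does not give a good $L^q$ approximation when the noise is small, so we obtain one by continuing the noise parameter into the complex plane. This idea comes from Stein's work on semigroups [Ste70] and its use on the hypercube [MN14, EI20]. The change of variable we use is in the style of Barvinok [Bar16].

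Finally, a low-degree polynomial in the players' inputs has an expectation that is a low-degree polynomial in $G$.

## 2 Preliminaries

**Notation.** The constants $d\ge1$ and $\delta,\gamma\in(0,1)$ are fixed, and hidden constants may depend on them. We assume $n$ is large. For a graph $A$, we write $|A|$ for its number of edges.

**Fact 2.1.** A function on $\mathcal G$ that is computed by adaptively inspecting the neighborhoods of at most $k$ vertices has degree at most $dk$.

*Proof.* Let $x_{uv}$ be the edge indicators. On $\mathcal G$,
$$\mathbf 1[N(v)=A]=\sum_{A'\supseteq A,\ |A'|\le d}(-1)^{|A'\setminus A|}\prod_{u\in A'}x_{uv},$$
where $A$ and $A'$ are vertex sets. Sum over the leaves of the decision tree. ∎

**Proposition 2.2 (Finner [Fin92]).** Let $\varphi_1,\dots,\varphi_m$ be functions of independent random variables. If each variable influences at most $q$ of the functions, then $\mathbb E\prod_i|\varphi_i|\le\prod_i\|\varphi_i\|_q$.

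### 2.1 Protocols and Streams

**Definition 2.3.** A *$T$-party test of rank $L$* is a function $\Phi$ of $T$ multisets of pairs from $[U]$, with values in $[0,1]$, of the form
$$\Phi(Y_1,\dots,Y_T)=\sum_{i=1}^L\prod_{t=1}^Tf_{i,t}(Y_t),$$
where each $f_{i,t}$ is complex-valued and $|f_{i,t}|\le1$.

A *randomized test* is a distribution over such tests. It *solves* Problem 1 if, when each edge goes to an independent uniform player, $\mathbb E\,\Phi\ge2/3$ on inputs to accept and $\mathbb E\,\Phi\le 1/3$ on inputs to reject.

A protocol with $c$ bits of communication gives a randomized test of rank $2^c$, by summing over accepting transcripts.

A streaming algorithm keeps $S\ge1$ qubits. It applies a channel at the start of each pass and on each edge, and it measures at the end. The channels may depend on the edge, the pass and a free random string. All passes use the same random order. Classical algorithms are a special case.

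**Proposition 2.4.** For every $T$, a $p$-pass algorithm for Problem 1 gives a randomized $T$-party test of rank $4^{S(pT+1)}$ that solves it.

*Proof.* Fix the random string, and let the algorithm ignore loops. Order each $Y_t$ uniformly and feed the algorithm $Y_1,\dots,Y_T$ in every pass. When edges go to random players, this is a uniformly random order.

The run applies $pT$ channels, each determined by one ordered block. Expand them in the basis of the $4^S$ matrix units. Channels do not increase the trace norm, so all their entries have modulus at most 1. The same holds for the entries of the initial state and of the accepting operator.

The acceptance probability is thus a sum over $4^{S(pT+1)}$ index sequences. In each term, collect the factors that belong to player $t$ and average them over the order of $Y_t$. ∎

### 2.2 Poisson Noise

Let $\Omega$ be finite. Let $\mu$ be the law of $X\in\mathbb N^\Omega$ with independent coordinates $X_\omega\sim\mathrm{Poisson}(\lambda_\omega)$, where $\lambda_\omega>0$. We view $X$ as a multiset.

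For $z\in[0,1]$, the *noise operator* is $P_zh(X)=\mathbb E\,h(X')$. Here $X'$ keeps each element of $X$ with probability $z$ and adds $\mathrm{Poisson}((1-z)\lambda_\omega)$ copies of each $\omega$.

**Proposition 2.5 (see [LP17]).** The products over $\omega$ of the Charlier polynomials
$$(j!\,\lambda_\omega^j)^{-1/2}\sum_{i=0}^j\binom ji(-\lambda_\omega)^{j-i}\,X_\omega(X_\omega-1)\cdots(X_\omega-i+1)$$
form an orthonormal basis of $L^2(\mu)$. The operator $P_z$ multiplies a basis element of total degree $j$ by $z^j$.

## 3 A Lifting Theorem for Robust Communication

The following theorem formalizes Result 1.

**Theorem 1.** There is a constant $C$ such that the following holds for $T=\lceil n^\gamma\rceil$ and $Cn\le U\le n^4$. If a randomized $T$-party test of rank $L$ solves the $\delta$-tolerant version of $(\mathcal Y,\mathcal N)$, then
$$\widetilde{\deg}(\mathcal Y,\mathcal N)=O\big(T\log n\cdot(\log L+T\log n)\big).$$
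If $U\ge n^3$, the test only needs to be correct on inputs of maximum degree at most $d$.

The upper bound on $U$ loses no generality, since a test for a larger vertex set also works for a smaller one.

### 3.1 Building Blocks

Put $R=\lceil2/\gamma\rceil$. Let $\mathcal K$ contain one representative of each connected graph with between 1 and $R$ edges and maximum degree at most $d$. We call its members *shapes*.

Let $\Gamma$ be a graph of maximum degree at most $d$, and color its edges independently and uniformly with colors from $[T]$. A *piece of color $t$* is a connected component of the edges of color $t$ that has at most $R$ edges.

For a subgraph $A\subseteq\Gamma$, let $\partial A$ be the number of edges outside $A$ that touch a vertex of $A$. Define
$$s_K(\Gamma)=\sum_{A\subseteq\Gamma,\ A\cong K}(1-1/T)^{\partial A}.$$
The expected number of pieces of color $t$ and shape $K$ is $T^{-|K|}s_K(\Gamma)$. On $\mathcal G$ we have $0\le s_K=O(n)$, and $s_K$ has degree at most $d(R+1)$ by Fact 2.1.

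Let $B$ be the matrix with entries $B_{K,K'}=s_K(K')$. When the shapes are ordered by size, $B$ is triangular with unit diagonal and entries in $[0,2^R]$. Hence $B^{-1}$ has entries $O(1)$.

Let $\eta>0$ be a small constant, fixed in Lemma 3.2. An *estimate* is a nonnegative vector $\hat s\in\mathbb R^{\mathcal K}$ with entries $O(n)$. Define
$$a(G)=2\eta n\,\mathbf 1+B^{-1}(\hat s-s(G)),\qquad \theta=\hat s+2\eta n\,B\mathbf 1 .$$
We call $\hat s$ *accurate* for $G$ if all entries of $a(G)$ lie in $[\eta n,3\eta n]$. The purpose of these definitions is the identity
$$s(G)+B\,a(G)=\theta, \tag{1}$$
whose right side does not depend on $G$. Note that $2\eta n\le\theta_K=O(n)$.

**Lemma 3.1.** For every $\ell$ there is a randomized algorithm that inspects $O(\ell)$ neighborhoods and outputs an estimate that is accurate for $G$ with probability $1-O(e^{-\ell})$.

*Proof.* Split each term of $s_K(G)$ equally among the vertices of $A$. The share of a vertex is $O(1)$ and is determined by $O(1)$ neighborhoods. Output $n$ times the average share of $O(\ell)$ random vertices, and apply Hoeffding's inequality. ∎

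### 3.2 A Noisy Copy

Until Section 3.4, fix an estimate $\hat s$. If it is accurate for $G$, we generate inputs for the players as follows.

> **The noisy copy of $G$.**
>
> 1. For each shape $K$, add $\mathrm{Poisson}(a_K(G))$ new disjoint copies of $K$, called *fillers*. Call the result $G^+$.
> 2. Color the edges of $G^+$ independently and uniformly with colors from $[T]$.
> 3. Delete each edge independently with probability $\eta$.
> 4. Give each vertex an independent uniform name in $[U]$.
>
> Player $t$ receives the multiset $Y_t$ of surviving edges of color $t$, written with these names. Let $H$ be the union of the $Y_t$.

**Lemma 3.2.** For small $\eta$ and large $C$, with probability at least $0.99$, $H$ is a simple graph and a $\delta$-noisy copy of $G$. If $U\ge n^3$, we may also require that $H$ has maximum degree at most $d$. Conditioned on any simple $H$, its edges go to independent uniform players.

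*Proof.* In expectation there are $O(\eta n)$ filler edges and deleted edges. Choose $\eta$ so that there are at most $\delta n/2$ of them with probability $0.998$. In that case $G^+$ has at most $2n$ vertices.

The expected number of edges with an endpoint whose name is shared is then $O(n^2/U)$. Each such edge costs two edits. The expected number of loops and repeated pairs is $O(n/U)$. Markov's inequality gives the first claim for large $C$.

If $U\ge n^3$, all names are distinct with probability $1-O(1/n)$. The last claim holds because step 2 is independent of the other steps. ∎

### 3.3 Reduction to Products on Poisson Space

Choose a constant $\sigma\in(0,1)$ with $\sigma\le\eta^R$ and $\sigma\theta_K\le\eta n$ for all $K$. Put
$$\rho=1-\sigma,\qquad \lambda_K=\rho\,\theta_K\,T^{-|K|}.$$

The number of fillers of shape $K$ whose edges all have color $t$ is Poisson with mean $a_KT^{-|K|}\ge\sigma\theta_KT^{-|K|}$. By Poisson splitting, we may set aside an independent $\mathrm{Poisson}(\sigma\theta_KT^{-|K|})$ number of them. We call these *private*.

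Pieces always refer to $G^+$ before the deletions. Let $Z_{t,K}$ be the number of non-private pieces of color $t$ and shape $K$. By (1),
$$\mathbb E\,Z_{t,K}=\lambda_K. \tag{2}$$

Identify each piece with its shape by a uniformly random isomorphism. A named piece is then an element of $\Omega=\bigsqcup_K[U]^{V(K)}$. Let $X_t\in\mathbb N^\Omega$ be the multiset of non-private named pieces of color $t$.

Let $\mu$ be the Poisson law with $\lambda_\omega=\lambda_K/U^{|V(K)|}$ for $\omega$ of shape $K$. It does not depend on $G$. All norms below refer to $\mu$.

**Lemma 3.3.** For every test $\Phi$ of rank $L$ there are functions $h_{i,t}$ on $\mathbb N^\Omega$, independent of $G$ and with $|h_{i,t}|\le1$, such that whenever $\hat s$ is accurate for $G$,
$$\mathbb E\,\Phi(Y_1,\dots,Y_T)=\sum_{i=1}^L\mathbb E\prod_{t=1}^T(P_\rho h_{i,t})(X_t)\ \pm\ O(1/n).$$

*Proof.* The graph $G$ has $O(n)$ connected subgraphs with $R+1$ edges. Each is monochromatic with probability $T^{-R}\le n^{-2}$. So discarding the edges that lie in no piece changes $\mathbb E\,\Phi$ by $O(1/n)$. We discard them.

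A piece of shape $K$ loses all its edges with probability $\eta^{|K|}\ge\sigma$. We can therefore perform step 3 in two stages. First, remove each piece with probability $\sigma$. Second, delete from each remaining piece a random set of edges whose law depends only on its shape.

Let $h_{i,t}(X)$ be the expectation of $f_{i,t}$ on the edges that remain after the second stage is applied to $X$.

The first stage keeps each element of $X_t$ with probability $\rho$. The private pieces of shape $K$ that it keeps are uniformly named, and their number is Poisson with mean $\rho\sigma\theta_KT^{-|K|}=(1-\rho)\lambda_K$. Together, these two effects are exactly $P_\rho$. Given $X_1,\dots,X_T$, all this randomness is independent across the players. ∎

The next two lemmas are the analytic core of the argument. They are proved in Section 4.

**Lemma 3.4 (Smoothing).** For all $q\ge2$ and $\rho\in(0,1)$ there is $\beta>1$ with the following property. For every Poisson law $\mu$, every $h$ with $|h|\le1$ and every $k$, there is a polynomial $g$ of degree at most $k$ with
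$$\|P_\rho h-g\|_q\le \frac{2\beta^{-k}}{\beta-1}.$$

**Lemma 3.5 (Decoupling).** There is a constant $q\ge 2$ such that, whenever $\hat s$ is accurate for $G$, all functions $\varphi_1,\dots,\varphi_T$ satisfy
$$\mathbb E\prod_t|\varphi_t(X_t)|\le n^{O(T)}\prod_t\|\varphi_t\|_q .$$

We also need to pass from polynomials in the $X_t$ to polynomials in $G$.

**Lemma 3.6.** Let $k\ge1$ and $Tk\le n$. Let $g_1,\dots,g_T$ be polynomials of degree at most $k$ with $\|g_t\|_2\le2$. There is a function on $\mathcal G$ of degree $O(Tk)$ that equals $\mathbb E\prod_tg_t(X_t)$ whenever $\hat s$ is accurate for $G$. Its modulus is at most $n^{O(Tk)}$ on all of $\mathcal G$.

*Proof.* We have $|\Omega|=n^{O(1)}$ and $n^{-O(1)}\le\lambda_\omega\le n^{O(1)}$. Expand each $g_t$ in the Charlier basis, where its coefficients have modulus at most 2. It follows that $\prod_tg_t$ is a combination of monomials of degree at most $Tk$ whose coefficients have total modulus $n^{O(Tk)}$.

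Write $X_t=X_t^G+X_t^{\rm fill}$, according to where the pieces come from. The two families are independent. It therefore suffices to show that the expectation of a monomial of degree $j\le n$ in either family extends to a function on $\mathcal G$ of degree $O(j)$ and modulus $n^{O(j)}$.

*Pieces of $G$.* The count $X^G_{t,\omega}$ is a sum over the $n^{O(1)}$ connected graphs $A$ with $V(A)\subseteq[n]$ and at most $R$ edges. The summand is the indicator that $A$ is a piece of color $t$ named $\omega$. The probability that $j$ given such events all occur depends only on the neighborhoods of at most $j(R+1)$ fixed vertices. Now apply Fact 2.1.

*Fillers.* Classify the non-private fillers by shape, coloring, identifications and names. The numbers of fillers of the various types are independent Poisson variables. Their means are affine functions of $a(G)$, and these functions have total modulus $O(n)$ for every $G\in\mathcal G$.

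Each filler contributes at most $R$ to each count. So a joint cumulant of $i$ counts is an affine function of $a(G)$ of modulus $O(nR^i)$. A moment of order $j$ is a sum, over at most $j^j$ set partitions, of products of cumulants. It is thus a polynomial of degree at most $j$ in $a(G)$, with modulus $n^{O(j)}$. We use this formula even when $\hat s$ is not accurate. Since $a(G)$ has degree $O(1)$, the claim follows. ∎

### 3.4 Proof of Theorem 1

Take $q$ from Lemma 3.5 and $\beta$ from Lemma 3.4. Let $k=\lceil C'(\log L+T\log n)\rceil$ for a large constant $C'$. We may assume $Tk\le n$, since every function on $\mathcal G$ has degree at most $dn$.

Fix a test $\Phi$ and an estimate $\hat s$. Let $g_{i,t}$ approximate $P_\rho h_{i,t}$ as in Lemma 3.4. Then $\|P_\rho h_{i,t}\|_q\le1$ and $\|g_{i,t}\|_q\le2$.

Replace the factors in Lemma 3.3 one at a time, and bound each difference by Lemma 3.5. Whenever $\hat s$ is accurate for $G$, this gives
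$$\Big|\mathbb E\,\Phi-\sum_i\mathbb E\prod_tg_{i,t}(X_t)\Big|\le O(1/n)+L\cdot T2^T\cdot n^{O(T)}\cdot\frac{2\beta^{-k}}{\beta-1}\le0.01 .$$

Apply Lemma 3.6 to each term, sum, take real parts, and average over the randomized test. We obtain a real function $Q_{\hat s}$ of degree $O(Tk)$ with $|Q_{\hat s}|\le Ln^{O(Tk)}=n^{O(Tk)}$ on $\mathcal G$.

If $\hat s$ is accurate for $G$, then $Q_{\hat s}(G)$ is within $0.01$ of the probability that the randomized test accepts the noisy copy. By Lemma 3.2, that probability is at least $0.65$ for $G\in\mathcal Y$ and at most $0.35$ for $G\in\mathcal N$.

It remains to remove the estimate. Run the algorithm of Lemma 3.1 with $\ell=O(Tk\log n)$, and define
$$Q(G)=\sum_{\hat s}\Pr[\text{the algorithm outputs }\hat s\text{ on }G]\cdot Q_{\hat s}(G).$$
By Fact 2.1, $Q$ has degree $O(Tk\log n)$. If the constant in $\ell$ is large, inaccurate estimates contribute error at most $O(e^{-\ell})\cdot n^{O(Tk)}\le0.01$.

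So $Q$ takes values in $[-0.02,1.02]$. It is at least $0.63$ on $\mathcal Y$ and at most $0.37$ on $\mathcal N$. Composing $Q$ with a fixed univariate polynomial gives the range and thresholds in the definition of approximate degree. ∎

## 4 Smoothing and Decoupling

### 4.1 Proof of Lemma 3.4

Write $h=\sum_jh_j$, where $h_j$ is the Charlier component of degree $j$. For $X\in\mathbb N^\Omega$, let
$$u_X(z)=\sum_jz^jh_j(X).$$
Since $|h_j(X)|\le\mu(X)^{-1/2}$, this function is analytic in the unit disc. By Proposition 2.5 it equals $P_zh(X)$ on $[0,1)$. We therefore have two bounds:
$$|u_X(z)|\le1\ \text{ for }z\in[0,1),\qquad\quad \mathbb E_{X\sim\mu}|u_X(z)|^2\le1\ \text{ for }|z|<1. \tag{3}$$

**An $L^q$ bound near the real segment.** Let $r=(1+\rho)/2$, and consider the disc $|z|<r$ with the slit $[0,r)$ removed. For $z$ in this domain, let $m(z)$ be the harmonic measure of the circle $|\zeta|=r$ seen from $z$.

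The domain is simply connected, so $m(z)\to0$ as $z$ approaches a point of the slit. Hence $[0,\rho]$ has an open neighborhood $W$ in the disc on which $m\le2/q$ off the slit. This neighborhood depends only on $q$ and $\rho$.

Fix $z\in W$ off the slit. Let $\zeta$ be a random point of the circle, drawn from the normalized harmonic measure seen from $z$. The function $v=\log\max(1,|u_X|)$ is subharmonic and nonnegative, and it vanishes on the slit. Thus $v(z)\le(2/q)\,\mathbb E_\zeta\, v(\zeta)$. By Jensen's inequality,
$$|u_X(z)|^q\le e^{2\,\mathbb E_\zeta v(\zeta)}\le\mathbb E_\zeta\big(1+|u_X(\zeta)|^2\big).$$
Taking the expectation over $X$ and using (3), we get
$$\mathbb E_X|u_X(z)|^q\le2\qquad\text{for all }z\in W. \tag{4}$$
On the slit, (4) is immediate from (3).

**Changing the variable.** For a small $b>0$, put
$$\alpha=1-e^{-\rho/b},\qquad\beta=\tfrac12(1+1/\alpha)>1,\qquad\psi(w)=-b\ln(1-\alpha w).$$
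Then $\psi(0)=0$ and $\psi(1)=\rho$.

For $|w|\le\beta$, the number $1-\alpha w$ has positive real part and modulus in $[(1-\alpha)/2,\,2]$. Hence
$$|\mathrm{Im}\,\psi(w)|\le b\pi/2,\qquad -b\ln2\le\mathrm{Re}\,\psi(w)\le\rho+b\ln2 .$$
Choose $b$ so small that this rectangle lies in $W$.

Expand $u_X(\psi(w))=\sum_jc_j(X)w^j$. Because $\psi(0)=0$, the coefficient $c_j$ is a linear combination of $h_0,\dots,h_j$. It is therefore a polynomial of degree at most $j$.

Cauchy's formula on $|w|=\beta$, Minkowski's inequality and (4) give $\|c_j\|_q\le2\beta^{-j}$. Since $P_\rho h=\sum_jc_j$, the polynomial $g=\sum_{j\le k}c_j$ has the required error. ∎

### 4.2 Proof of Lemma 3.5

Let $\chi\ge\max(d,R)$ be a constant such that every edge of $G$ touches at most $\chi$ connected subgraphs with at most $R$ edges. We prove the lemma with $q=2\chi$.

**Averaging over names.** Condition on everything except the names. Pieces of the same color are vertex-disjoint. So $X_t$ is distributed as $\mu$ conditioned on having $Z_{t,K}$ elements of each shape $K$.

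The name of a vertex influences at most $d\le q$ of the $X_t$. Write $\pi(z,\lambda)=e^{-\lambda}\lambda^z/z!$. Proposition 2.2 gives
$$\mathbb E\prod_t|\varphi_t(X_t)|\le\prod_t\|\varphi_t\|_q\cdot\mathbb E\prod_{t,K}\pi(Z_{t,K},\lambda_K)^{-1/q}. \tag{5}$$
It remains to show that the last expectation is $n^{O(T)}$.

**Large deviations of the counts.** We claim that for all reals $y_{t,K}$,
$$\mathbb E\exp\Big(\frac1\chi\sum_{t,K}y_{t,K}Z_{t,K}\Big)\le\exp\Big(\frac1\chi\sum_{t,K}\lambda_K(e^{y_{t,K}}-1)\Big). \tag{6}$$
For a connected subgraph $A$ with at most $R$ edges, let $\xi_A=y_{t,K}$ if $A$ is a piece of color $t$ and shape $K$. Let $\xi_A=0$ if $A$ is not a piece.

In $G$, the color of an edge influences at most $\chi$ of the $\xi_A$. Proposition 2.2 gives
$$\mathbb E\prod_Ae^{\xi_A/\chi}\le\prod_A\big(\mathbb E\,e^{\xi_A}\big)^{1/\chi}\le\exp\Big(\frac1\chi\sum_A\mathbb E\,(e^{\xi_A}-1)\Big).$$

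The non-private colored fillers form a Poisson process, independent of the coloring of $G$. Each filler has at most $R\le\chi$ pieces, so convexity gives
$$e^{\sum_A\xi_A/\chi}-1\le\frac1\chi\sum_A(e^{\xi_A}-1),$$
with the sums taken over that filler. The formula for the Laplace transform of a Poisson process now gives the same bound for the fillers as for $G$. Multiplying the two bounds and using (2) proves (6).

**Summing over the counts.** Let $I(z,\lambda)=z\ln(z/\lambda)-z+\lambda\ge0$. Apply (6) with $y_{t,K}=\ln(z_{t,K}/\lambda_K)$, taking a limit when $z_{t,K}=0$. This yields
$$\Pr[Z=z]\le\prod_{t,K}e^{-I(z_{t,K},\lambda_K)/\chi}.$$

Stirling's bound gives $\pi(z,\lambda)^{-1}\le e(z+1)e^{I(z,\lambda)}$. Since $q=2\chi$, the last expectation in (5) is at most
$$\prod_{t,K}\ \sum_{z\ge0}e(z+1)\,e^{-I(z,\lambda_K)/q}.$$
We have $I(z,\lambda)\ge z$ for $z\ge e^2\lambda$, and $\lambda_K=O(n)$. So each sum is $O(n^2)$. There are $O(T)$ factors, which proves the lemma. ∎

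## 5 Implications for Random Order Streaming Algorithms

**Theorem 2.** Fix $d,\delta,\gamma>0$ and let $U\ge Cn$. Any classical or quantum algorithm that solves the $\delta$-tolerant version of $(\mathcal Y,\mathcal N)$ in $p$ passes over a random order stream with space $S$ has
$$pS=\Omega\big(n^{-\gamma}\cdot\widetilde{\deg}(\mathcal Y,\mathcal N)\big).$$

*Proof.* Apply Proposition 2.4 and Theorem 1 with $T=\lceil n^{\gamma/3}\rceil$. Then $\log L=O(pTS)$, so the approximate degree is $O(T^2pS\log^2n)=O(n^\gamma pS)$. ∎

The applications below take $U=\Theta(n)$. Each needs only a lower bound on approximate degree.

### 5.1 Vertex Cover and Isomorphism

We use the following result of [BOT02]. For every integer $c$ there is $\alpha>0$ such that, for all large $n_0$, there is a matrix $A\in\mathbb F_2^{cn_0\times n_0}$ with these properties:

- each row has three ones and each column has $3c$ ones;
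- any $\alpha n_0$ rows are linearly independent.

**Corollary 5.1.** Items 3 and 4 of Result 2 hold. In item 4 there are a fixed graph $G_0$ and, for every $\delta>0$, the task is to distinguish inputs within $\delta n$ edits of a copy of $G_0$ from inputs at least $n/10$ edits away, ignoring isolated vertices.

*Proof.* Let $m=cn_0$ and $b\in\mathbb F_2^m$. Let $G_b$ be the conflict graph [FGL+96] of the system $Ax=b$. It has four vertices per equation, one for each satisfying assignment, indexed by the values of the first two variables. Two vertices are adjacent if they disagree on a variable.

This graph has $n=4m$ vertices and bounded degree. Its independence number is the largest number of equations that can be satisfied together. Each edge indicator depends on at most two bits of $b$.

If $b$ is in the column space of $A$, then $G_b\cong G_0$, and the minimum vertex cover has size $3m$. If $b$ is uniform and $c$ is large, a union bound over assignments shows that, with probability $1-o(1)$, the minimum cover has size at least $(7/2-\epsilon')m$. Here $\epsilon'>0$ is as small as we like. Let $\mathcal Y$ and $\mathcal N$ consist of the graphs $G_b$ of these two kinds.

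A uniform element of the column space is $\alpha n_0$-wise uniform. So any function of degree at most $\alpha n_0/2$ has the same mean under the two distributions of $b$. Hence $\widetilde{\deg}(\mathcal Y,\mathcal N)=\Omega(n)$.

One edit changes the vertex cover size by at most one. For small $\delta$ and $\epsilon'$, an algorithm for either item therefore solves the $\delta$-tolerant problem. Apply Theorem 2. ∎

### 5.2 A Degree Bound for Random Regular Graphs

This subsection adapts the two-parameter argument of [AS04, ACL11]. Near-optimal quantum query bounds for bipartiteness and expansion are proved in [KSS26], and we claim no novelty for the exponent below. We include a proof for the distributions we need.

Let $N\le n$ be a multiple of $2l$, and put $M=N/l$. Choose $l$ disjoint random groups of $M$ vertices in $[n]$. On each group place $d$ independent uniform perfect matchings, labeled $1,\dots,d$. From this labeled multigraph we form three simple graphs, merging parallel edges at the end:

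- $\Gamma(l,N)$ keeps all edges.
- $\Gamma^{\rm rnd}(l,N)$ keeps each labeled edge independently with probability $1/2$.
- $\Gamma^{\rm bip}(l,N)$ keeps the edges that cross a uniformly random bipartition.

Let $N_0$ be the largest multiple of 4 that is at most $n/2$.

**Proposition 5.2.** Let $Q:\mathcal G\to[0,1]$. Suppose the mean of $Q$ differs by at least $1/4$ between $\Gamma(1,N_0)$ and $\Gamma(2,N_0)$, or between $\Gamma^{\rm bip}(1,N_0)$ and $\Gamma^{\rm rnd}(1,N_0)$. Then $Q$ has degree $\Omega(n^{1/3}/\log n)$.

For $\kappa\ge2$, put
$$D(z)=\prod_{j=1}^\kappa\big(1-(2j-1)z\big)^{\lfloor\kappa/j\rfloor}.$$
Call a pair $(l,N)$ as above *admissible* if $M\ge2\kappa$. For admissible pairs, $\max(0,\,1-2\kappa^2/M)\le D(1/M)\le1$.

**Lemma 5.3.** Let $F$ be a set of at most $\kappa$ labeled edges on $[n]$. On admissible pairs, $D(l/N)\cdot\Pr[F\text{ is present}]$ equals a polynomial in $l$, $N$ and $1/N$ with all exponents $O(\kappa\log\kappa)$. If $F$ contains a cycle, this polynomial is divisible by $l$. Two parallel edges count as a cycle.

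*Proof.* We may assume that the edges of each label form a matching, since otherwise the probability is zero. Let $F$ have $v$ vertices, $e$ edges and $c$ components.

Assign the components to independent uniform groups. Suppose group $g$ receives $v_g$ vertices and $e_{g,i}$ edges of label $i$. With $z=1/M=l/N$, counting embeddings gives
$$\Pr[F\text{ is present}]=\frac{N^{v-e}\,l^{\,e-v+c}}{n(n-1)\cdots(n-v+1)}\,\mathbb E\,W,\qquad W=\prod_g\frac{\prod_{j<v_g}(1-jz)}{\prod_{i}\prod_{j=1}^{e_{g,i}}\big(1-(2j-1)z\big)} .$$

The factor $1-(2j-1)z$ occurs at most $\kappa/j$ times in the denominator. So $D(z)W$ is a polynomial in $z$ of degree $O(\kappa\log\kappa)$. The exponent $e-v+c$ is nonnegative, and it is positive if $F$ has a cycle.

It remains to rule out negative powers of $l$. We show that the coefficient of $z^J$ in $\mathbb E\,W$ is a polynomial of degree at most $J$ in $1/l$. Multiplication by $D(z)$ preserves this property, and $z^Jl^{-r}=N^{-J}l^{J-r}$.

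The coefficient of $z^j$ in $\log W$ is a sum over groups of a polynomial in $v_g,e_{g,1},\dots,e_{g,d}$. By the formula for power sums, this polynomial has degree at most $j+1$ and no constant term. The coefficient is therefore a linear combination of indicators that at most $j+1$ given components lie in the same group.

Exponentiating, the coefficient of $z^J$ in $W$ is a linear combination of indicators of systems of at most $J$ equalities between the groups of components. Each such indicator has mean $l^{-r}$ for some $r\le J$ that does not depend on $l$. ∎

**Fact 5.4.** Let $f$ be a real polynomial of degree at most $k$, where $k\ge1$. Suppose every point of $[-1,1]$ is within $1/(64k)$ of a point of $[-1,1]$ where $|f|\le1$. Then $|f(0)|\le2$.

*Proof.* Let $g(x)=f(x)(1-x^2)^{10k}$, and let $\|g\|>0$ be its maximum modulus on $[-1,1]$. Chebyshev's growth bound gives, on $[-1,1]$,
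$$|f|\le8^k\max_{|x|\le1/4}|f(x)|\le8^k(16/15)^{10k}\|g\| .$$
For $|x|>1/2$ this implies $|g(x)|\le8^k(4/5)^{10k}\|g\|<\|g\|$. So the maximum is attained in $[-1/2,1/2]$.

On $[-3/4,3/4]$, Bernstein's inequality gives $|g'|\le32k\|g\|$. Hence $|g|\ge\|g\|/2$ at some point where $|f|\le1$. It follows that $|f(0)|\le\|g\|\le2$. ∎

*Proof of Proposition 5.2.* Let $\kappa=\max(2,\,d\cdot\deg Q)$. We may assume $\kappa\le n^{1/3}$.

In the first case, let $\Psi(l,N)=D(l/N)\,\mathbb E\,Q(\Gamma(l,N))$. In the second case, let $\Psi(l,N)$ be $D(l/N)$ times the difference of the means of $Q$ on $\Gamma^{\rm bip}(l,N)$ and $\Gamma^{\rm rnd}(l,N)$.

Each edge indicator of the simple graph has degree at most $d$ in the indicators of the labeled edges. By Lemma 5.3, $\Psi$ is a polynomial in $l$, $N$ and $1/N$ whose exponents are at most some $\Lambda$, where $\kappa\le\Lambda=O(\kappa\log\kappa)$. Also $|\Psi|\le1$ on admissible pairs.

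In the second case, the two rules for keeping edges have the same distribution on any forest. Only sets $F$ with a cycle contribute to the difference, so $\Psi(0,N)=0$.

Fix an integer $1\le l\le c_0n/\Lambda$, where $c_0$ is a small constant. The function
$$f(x)=(1-x^2/4)^\Lambda\,\Psi\big(l,\,N_0(1+x/2)\big)$$
is a polynomial of degree at most $3\Lambda$. Every multiple of $2l$ in $[N_0/2,\,3N_0/2]$ gives an admissible pair. So $|f|\le1$ on a grid of spacing $4l/N_0$ in $[-1,1]$. For small $c_0$, Fact 5.4 gives $|\Psi(l,N_0)|\le2$.

The polynomial $l\mapsto\Psi(l,N_0)$ thus has degree at most $\Lambda$ and is bounded by 2 on $\Omega(n/\Lambda)$ consecutive integers. Since $D(1/N_0)$ and $D(2/N_0)$ are $1-o(1)$, it changes by at least $1/5$ between two consecutive ones. These are $l=1,2$ in the first case and $l=0,1$ in the second.

A polynomial that is bounded on $m$ consecutive integers and has such a jump has degree $\Omega(\sqrt m)$ [NS94]. Hence $\Lambda^3=\Omega(n)$. ∎

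### 5.3 Max-Cut and Balanced Separators

The *minimum balanced separator* of a graph is the least number of edges crossing a cut in which each side has at least a third of the total degree.

**Corollary 5.5.** Items 1 and 2 of Result 2 hold.

*Proof.* Fix a small $\epsilon'>0$ and take $d$ large. We use Azuma's inequality and a union bound over the $2^{N_0}$ cuts. With probability $1-o(1)$, the following hold simultaneously for every cut $(A,\bar A)$ of the $N_0$ chosen vertices:

- in $\Gamma(1,N_0)$ it has $d|A||\bar A|/N_0\pm\epsilon'dN_0$ edges;
- in $\Gamma^{\rm rnd}(1,N_0)$ it has $d|A||\bar A|/(2N_0)\pm\epsilon'dN_0$ edges.

Merging parallel edges removes only $O(1)$ edges in expectation, which is absorbed in these errors.

*Max-Cut.* With probability $1-o(1)$, the maximum cut is at least $(1/4-2\epsilon')dN_0$ in $\Gamma^{\rm bip}(1,N_0)$. It is at most $(1/8+\epsilon')dN_0$ in $\Gamma^{\rm rnd}(1,N_0)$. Noise changes each value by at most $\delta n$.

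*Separators.* A typical $\Gamma(2,N_0)$ consists of two halves of nearly equal total degree with no edges between them. For small $\delta$, any noisy copy of it has a balanced separator of size at most $\delta n$.

In a noisy copy of a typical $\Gamma(1,N_0)$, each side of a balanced cut contains at least $N_0/4$ of the chosen vertices. Such a cut has at least $dN_0/10$ edges. The ratio between the two cases exceeds any given constant once $\delta$ is small enough.

In both problems, let $\mathcal Y$ and $\mathcal N$ be the sets of typical outcomes of the two distributions. The approximation algorithm solves the $\delta$-tolerant problem. By Proposition 5.2, $\widetilde{\deg}(\mathcal Y,\mathcal N)=\Omega(n^{1/3}/\log n)$. Apply Theorem 2. ∎
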